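\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Stab}{Stab}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
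\numberwithin{equation}{section}

\title{Super-approximation for congruence subgroups\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How fast does a finitely generated linear group over a global function field fill its congruence quotients? We show that if the identity component of its Zariski closure is semisimple, then its Cayley graphs modulo \emph{all} non-zero ideals form a family of expanders. Only finitely many characteristics, determined by the root system, are excluded; for $\SL_n$ the condition is $p\nmid n$. The published results for thin groups in positive characteristic are confined to special square-free moduli.

The proof has two new ingredients. One is an approximation theorem for subgroups, which controls the congruence subgroups that come from subrings. The other is a passage from square-free to arbitrary moduli by means of expansions in an almost square-free base.
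\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns arbitrary congruence subgroups of linear groups over global function fields. A theorem that is uniform in all congruence subgroups requires some control of their structure. Over $\Q$, such control is given by the approximation principle of Finis and Lapid \cite{FL}: for $G$ simply connected, an open subgroup of $G(\Z_p)$ of level $p^n$ lies, up to bounded index and modulo $p^{\lceil\varepsilon n\rceil}$, in a proper algebraic subgroup. They raise the case of function fields, where the situation is different. For example, the groups $\SL_2(\F_p[[t^p,t^{pm+1}]])$, $m\ge1$, are open in $\SL_2(\F_p[[t]])$ and have unbounded level, yet all of them contain the Zariski dense group $\SL_2(\F_p[[t^p]])$. More generally, every subring of $\F_p[t]/(f)$ gives rise to a congruence subgroup, and these have no counterpart over $\Z$.

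Subrings are also an obstacle to \emph{super-approximation}, the assertion that a finitely generated Zariski dense group expands in all of its congruence quotients. Our main result (Theorem \ref{main}) establishes this property over function fields. Let $\Gamma$ be a finitely generated linear group over a global function field of characteristic $p$, and assume that the identity component of its Zariski closure is semisimple. Assume also that $p\nmid n$ for each factor of type $A_{n-1}$, and that $p>3$ if other types occur. Then for the lazy random walk $\mu$ on $\Gamma$ there is $\lambda<1$ such that
\begin{equation}\label{mixing}
\left|\mu^{*\ell}(\gamma\Delta)-\frac1{[\Gamma:\Delta]}\right|\le\lambda^\ell
\end{equation}
for all $\ell$, all $\gamma\in\Gamma$ and all congruence subgroups $\Delta$ of $\Gamma$. The group $\Gamma$ need not be a lattice, and there is no condition on the level of $\Delta$. Under these hypotheses, this is the function field case of the super-approximation conjecture; see \cite[Conjecture 2.25]{Lu} and \cite[Conjecture 4]{LoS}.

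In characteristic zero the subject begins with the work of Bourgain and Gamburd on prime moduli \cite{BG}. Square-free moduli and their bounded powers are treated in \cite{BGS,Va,SGV,SG}, and results for arbitrary moduli are in \cite{BV,HdS,TZ}. The latter rely on random walks on real tori or on sum-product theorems in quotients of rings of algebraic integers. In positive characteristic, Bradford \cite{Br} obtained expansion for subgroups of $\SL_2(\F_p[t])$ modulo certain square-free ideals. Longo and Salehi Golsefidy \cite{LoS} treated absolutely almost simple groups over rational function fields, for square-free moduli whose prime factors have distinct degrees without small prime divisors. We know of no published result for general thin groups that allows all square-free moduli, or the powers of a single prime.

The first step of the proof (\S\ref{secsub}) is our substitute for the approximation principle. Theorem \ref{approx} says that a subgroup which is visited at time $\ell$ with probability at least $e^{-c\ell}$ is dense in the congruence completion, outside a set of primes of total degree $O(\ell)$. To see this, we use the traces of its short elements to map the underlying curve into affine space. The subrings that could contain these traces correspond to singularities of the image. A plane model would only give the bound $O(\ell^2)$. But the traces span a space of dimension $\gg\ell$, and a bound of Castelnuovo type then gives $O(\ell)$.

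In \S\ref{secsf} we pass from subgroups to subsets, for square-free moduli. Here we follow the plan of Varj\'u \cite{Va}. From that paper we take the use of trees (which goes back to \cite{BGS}), the conditioning on cosets, and the study of a section that is almost a homomorphism. Theorem \ref{approx} is what allows arbitrarily many isomorphic simple factors.

The step from square-free to arbitrary moduli (\S\ref{secring}) rests on an elementary observation. Suppose that a set of polynomials covers the residues modulo $u$ and contains $u$. Then the sums $\sum_{j<J}x_ju^j$, with digits $x_j$ from the set, occupy a large part of the polynomials of their degree. They are therefore dense modulo \emph{every} polynomial of degree at most $J\deg u$. The Riemann--Hurwitz formula lets us choose $u$ almost square-free, so that \S\ref{secsf} supplies the digits. No further sum-product theorem is needed. In \S\ref{secall} we use the resulting sums in the Lie algebra to fill the congruence layers, as Bourgain and Varj\'u do in \cite{BV}. The method of \cite{BG} then gives the spectral gap.

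The appendix collects the facts on finite groups of Lie type that we use. We do not treat the excluded characteristics, non-reductive Zariski closures, or base rings of higher dimension.

\section{The super-approximation theorem}

\subsection{Statement of the result}
Let $K_0$ be a global function field of characteristic $p$, and let $O_0$ be the ring of functions that are regular outside a finite non-empty set of places. We call $p$ \emph{admissible} for a semisimple group if, over an algebraic closure, each simple factor of its simply connected cover has an irreducible adjoint representation. For type $A_{n-1}$ this means that $p\nmid n$. For the other types it holds whenever $p>3$.

\begin{theorem}\label{main}
Let $\Gamma\subset\GL_N(O_0)$ be generated by a finite symmetric set $\Omega$. Suppose that the identity component of the Zariski closure of $\Gamma$ is semisimple and that $p$ is admissible for it. Then the Cayley graphs of the images of $\Gamma$ in $\GL_N(O_0/\q)$ with respect to $\Omega$, where $\q$ runs over all non-zero ideals of $O_0$, form a family of expanders.
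\end{theorem}

Let $\mu$ be the average of the point mass at $1$ and the uniform measure on $\Omega$, and let $\hat\Gamma$ be the closure of $\Gamma$ in $\GL_N(\hat O_0)$. An equivalent form of the theorem is that $\Gamma$ has \emph{spectral gap}: the norm $\lambda$ of $\mu$ on $L^2_0(\hat\Gamma)$ is less than one. This gives \eqref{mixing}. The property does not depend on $\Omega$.

\begin{remark}
The theorem is of interest already at one place. If $p\nmid n$, it shows that every finitely generated dense subgroup of $\SL_n(\F_p[[t]])$ whose entries are algebraic over $\F_p(t)$ acts on this compact group with spectral gap.
\end{remark}

\subsection{The general setup}\label{setup}
Spectral gap passes from a subgroup of finite index to $\Gamma$. Indeed, an almost invariant vector is close to a function that is constant on the finitely many cosets of the closure of the subgroup. It also passes to continuous quotients of $\hat\Gamma$. We may therefore extend $K_0$ and assume that the Zariski closure of $\Gamma$ is connected, split and non-trivial.

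Following Pink, we regard the $r$ simple factors of its adjoint group as one group over the ring $K_0^r$. The \emph{trace} of an element is the tuple of its traces in the adjoint representations. A \emph{semisimple subring} is a subring that is a product of fields. Let $K\subset K_0^r$ be the smallest semisimple subring containing the traces of $\Gamma$; it is a product of global function fields. For admissible $p$, the results of \cite[\S3]{Pi1} and \cite[Theorem 0.2]{Pi2} give the following.
\begin{itemize}
\item The ring $K$ does not change on passing to a subgroup of finite index. The adjoint group descends to $K$, with the image of $\Gamma$ in its $K$-points.
\item Let $G$ be the simply connected cover of the descended group, $\tilde\Gamma\subset G(K)$ the preimage of the image of $\Gamma$, and $S$ the set of places of $K$ at which $\tilde\Gamma$ is unbounded. Then the closure of $\tilde\Gamma$ in the adelic points of $G$ outside $S$ is open.
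\end{itemize}
The cokernel of $G(K)\to G^{\ad}(K)$ is abelian of finite exponent, so the image of $\tilde\Gamma$ in $\GL_N(K_0)$ is commensurable with $\Gamma$. Since isogenies are finite, no prime of $O_0$ lies over $S$. Thus, up to finite index, $\hat\Gamma$ is a continuous quotient of the closure of $\tilde\Gamma$. We choose a smooth model of $G$, change $N$, and replace $\Gamma$ by a subgroup of finite index of $\tilde\Gamma$. This brings us to the following situation, which we keep from now on.

The ring $K=K_1\times\dots\times K_s$ is a product of global function fields. The finite set $S$ contains a place of each $K_i$, and $O=\prod O_i$ is the ring of $S$-integers. The group $G$ is a smooth closed subgroup scheme of $\GL_N$ over $O$. Its generic fibres $G_i$ are simply connected and absolutely almost simple, with absolutely irreducible Lie algebras $\g_i$. Ideals of $O$ are always of finite index. We write $G(\fa)$ for the kernel of $G(\hat O)\to G(O/\fa)$, and $\Gamma(\fa)=\Gamma\cap G(\fa)$.

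\begin{definition}
A subgroup of $G(O)$ is \emph{fibrewise dense} if its projection to each $G_i$ is Zariski dense. It is \emph{full} if, in addition, its traces lie in no proper semisimple subring of $K$.
\end{definition}

The group $\Gamma\subset G(O)$ is finitely generated, and all its subgroups of finite index are full. Its closure is $\hat\Gamma=G(\fa_0)$ for an ideal $\fa_0$ that is proper in each $O_i$. In particular, each projection of $\Gamma$ embeds in a pro-$p$ group, so $\Ad$ is injective on it.

Let $\g$ be the Lie algebra of $G$ over $O$, and let $\cM=\End_O(\g)$. Put $|\fa|=|O/\fa|$ and $w(\fa)=\log|\fa|$. For a finite set $I$ of primes put
\[
\fr_I=\prod_{\p\in I}\p,\qquad w(I)=w(\fr_I),\qquad H_\p=G(O/\p),\qquad H_I=\prod_{\p\in I}H_\p .
\]
We call $w(I)$ the weight of $I$. All but finitely many primes are prime to $\fa_0$ and satisfy Lemma \ref{finite}; we call them \emph{good}. The \emph{density} of a set in a finite quotient is the proportion of the quotient covered by its image. Implied constants may depend on $\Gamma$ and $\Omega$.

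For $x\in O$ let $h(x)=\sum_{v\in S}\log\max(1,|x|_v)$. If no component of $x$ is zero, then $w(xO)\le h(x)$. Let $B_\ell$ be the ball of radius $\ell$ in $\Gamma$. On $B_\ell$, a fixed regular function has $h=O(\ell)$. For an ideal $\fa$ of $O_i$ and positive numbers $b_v$, the elementary bound for Riemann--Roch spaces gives
\begin{equation}\label{RR}
\#\{x\in\fa:|x|_v\le b_v\text{ for the places $v\in S$ of $K_i$}\}\ll\max\Big(1,|\fa|^{-1}\prod_v b_v\Big).
\end{equation}

Finally, for $A\subset\Gamma$ put
\[
m_\ell(A)=\max_{\gamma\in\Gamma}\mu^{*\ell}(\gamma A).
\]
This is subadditive in $A$ and non-increasing in $\ell$. We say that $A$ is \emph{symmetric} if $1\in A=A^{-1}$, and we write $A^k$ for the $k$-fold product set. For symmetric $A$ we have
\begin{equation}\label{short}
m_\ell(A^2\cap B_{2\ell})\ge m_\ell(A),
\end{equation}
since $A^2\cap B_{2\ell}$ contains a left translate of $\gamma A\cap B_\ell$ for each $\gamma$.

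\subsection{Reduction to a statement on product sets}
The following theorem will be proved in \S\ref{secall}. Its form is modelled on \cite{BV,HdS}.

\begin{theorem}\label{product}
For every $\varepsilon>0$ there exist $\delta>0$ and $k$ such that the following holds for all large $n$. If $A\subset\Gamma$ is symmetric, $m_n(A)\ge e^{-\delta n}$ and $w(\q)\le n$, then $A^k$ has density at least $e^{-\varepsilon n}$ in $G(O/\q)$.
\end{theorem}

We first deduce Theorem \ref{main} from it. The \emph{level} of a representation $\sigma$ of $\hat\Gamma$ is the largest ideal $\q$ such that $\sigma$ is trivial on $\hat\Gamma\cap G(\q)$.

\begin{lemma}\label{quasi}
An irreducible representation $\sigma$ of $\hat\Gamma$ of level $\q$ has dimension $\gg|\q|^{1/8}$.
\end{lemma}

\begin{proof}
As $\sigma$ is a tensor product, we may take $\q=\p^m$. We must show that $\dim\sigma\ge|\p|^{m/8}$ if $\p$ is good, and that this holds up to a constant for each other $\p$. For good $\p$ and $m=1$ use Lemma \ref{finite}(2). Now let $m\ge2$, with $m$ large if $\p$ is not good, and put $r=\lfloor m/2\rfloor$. The restriction of $\sigma$ to $G(\p^{m-r})/G(\p^m)\simeq\g/\p^r\g$ contains a character given by a surjective linear form $\xi:\g\to O/\p^r$. The size of the orbit of $\xi$ is a lower bound for $\dim\sigma$.

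For $m\le3$ the orbit has at least $|\p|^{1/2}$ elements, by Lemma \ref{finite}(2) and (6). For $m\ge4$ let $b=\lceil r/2\rceil$ and let $\varpi$ be a uniformizer. The orbit under $G(\p^b)$ consists of the forms $\xi+\varpi^b\xi\circ\ad Y$, $Y\in\g$. Locally $[\g,\g]\supset\p^c\g$, where $c=0$ for good $\p$. So there are at least $|\p|^{r-b-c}=|\p|^{\lfloor m/4\rfloor-c}$ such forms.
\end{proof}

We use the weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Ta}. It states that if $\nu$ is a symmetric probability measure on a finite group, $\Theta\ge2$ and $\|\nu*\nu\|_2\ge\Theta^{-1}\|\nu\|_2$, then there are a symmetric set $Y$ and an element $x$ with
\begin{equation}\label{BSG}
\nu(xY)\ge\Theta^{-O(1)},\qquad|Y|\le\Theta^{O(1)}\|\nu\|_2^{-2},\qquad|Y^k|\le\Theta^{O(k)}|Y|\quad(k\ge1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma$ be a non-trivial irreducible representation of level $\q$. Put $n=\lceil w(\q)\rceil$ and $\lambda_\sigma=\|\sigma(\mu)\|<1$. Only finitely many $\sigma$ have bounded $n$, so we may assume that $n$ is large. Let $Q$ be the image of $\Gamma$ modulo $\q$, and $\nu_t$ the image of $\mu^{*t}$. Take $\delta$ and $k$ from Theorem \ref{product} with $\varepsilon=1/32$, and let $\beta>0$ be small in terms of them.

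Since $|Q|\le e^{N^2n}$, there is $t=2^jn$ with $0\le j\le N^2/\beta$ such that $\|\nu_{2t}\|_2\ge e^{-\beta n}\|\nu_t\|_2$. Let $A\subset\Gamma$ be the preimage of the set $Y$ in \eqref{BSG}. Then $m_n(A)\ge m_t(A)\ge e^{-\delta n}$, and hence
\[
e^{-n/32}|Q|\le|Y^k|\le e^{O(k\beta n)}\|\nu_t\|_2^{-2}.
\]
By the Plancherel formula, $\lambda_\sigma^{2t}\dim\sigma\le|Q|\,\|\nu_t\|_2^2\le e^{n/16}$. Lemma \ref{quasi} now gives $\lambda_\sigma^{2t}\le e^{-n/32}$. As $t/n$ is bounded, $\lambda_\sigma$ is bounded away from $1$.
\end{proof}

\section{The approximation theorem for subgroups}\label{secsub}

\subsection{Statement of the result}

\begin{theorem}\label{approx}
There are constants $0<\kappa\le1$ and $C\ge1$ with the following properties, for every subgroup $\Delta$ of $\Gamma$.
\begin{enumerate}
\item If $\Delta$ is not full, then $m_\ell(\Delta)\le e^{-4\kappa\ell}$ for all $\ell$.
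\item If $\ell\ge C$ and $m_\ell(\Delta)\ge e^{-3\kappa\ell}$, then there is a set $\cE$ of primes with $w(\cE)\le C\ell$ such that $\Delta$ is dense in $\prod_{\p\notin\cE}G(O_\p)$.
\end{enumerate}
\end{theorem}

The second part is a quantitative strong approximation theorem. What matters below is that the bound for $w(\cE)$ is linear in $\ell$.

\subsection{Subgroups that are not full}
Let $E$ be a semisimple subring of $K$. An \emph{$E$-form} is an $E$-subalgebra $\cB$ of $\cM\otimes K$ with $\cB\otimes_EK=\cM\otimes K$. Over each field factor of $E$ it is a central simple algebra, and its traces lie in $E$.

\begin{lemma}\label{forms}
Let $A\subset\Gamma$ be symmetric. Suppose that $\Ad(A^k)$ spans each $\End(\g_i)$ and that the traces of $A^{2k+1}$ lie in $E$. Then the $E$-span of $\Ad\langle A\rangle$ is an $E$-form.
\end{lemma}

\begin{proof}
We may assume that $E$ is a field. Choose $e_1,\dots,e_r\in\Ad(A^k)$ forming a basis in a component $\End(\g_i)$ of largest dimension. Then $\det(\tr(e_ae_b))$ is a non-zero element of $E$, so it is non-zero in every component. Hence the $e_a$ form a $K$-basis of $\cM\otimes K$. The coordinates of $x\in\Ad(A^{k+1})$ are determined by the traces $\tr(xe_a)$ and $\tr(e_ae_b)$, so they lie in $E$. The $E$-span of the $e_a$ therefore contains $1$ and is stable under left multiplication by $\Ad A$.
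\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}(1)]
If $\Delta$ fixes a point of a $\Gamma$-set $X$, then $m_\ell(\Delta)$ is at most the $\ell$-th power of the norm of $\mu$ on $\ell^2(X)$. This norm is less than one if and only if $X$ has no invariant mean. We exhibit two sets $X_1$, $X_2$ without invariant means such that every subgroup that is not full fixes a point of one of them.

Let $X_1$ be the set of proper non-zero subspaces of the $\g_i$. Suppose that the projection of $\Delta$ to $G_i$ is not Zariski dense. If it is infinite, then $\Delta$ fixes the Lie algebra of its closure. If it is finite, then it is a $p$-group and fixes a line. In both cases $\Delta$ fixes a point of $X_1$.

An invariant mean on $X_1$ would give an invariant probability measure on a Grassmannian of some $\g_i\otimes K_v$, where we choose $v$ such that $\Gamma$ is unbounded at $v$. Use the Pl\"ucker embedding, and let $\mathbb P(U)$ be a projective subspace of positive measure and of minimal dimension. It has a finite orbit under $\Gamma$, so it is stable under $G_i$. By Furstenberg's lemma \cite[\S3.2]{Zi}, a group preserving a finite non-zero measure on $\mathbb P(U)$ that vanishes on proper subspaces is bounded in $\PGL(U)$. Hence $G_i\to\PGL(U)$ is not a finite morphism, and so it is trivial. Then $G_i$ fixes a point of the Grassmannian, contrary to the irreducibility of $\g_i$.

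Let $X_2$ be the set of all $E$-forms for all proper semisimple subrings $E$, with the action by conjugation. By Lemma \ref{forms}, a fibrewise dense subgroup that is not full fixes a point of $X_2$. By the Skolem--Noether theorem, an element normalizing an $E$-form $\cB$ lies in $K^\times\cB^\times$. This has two consequences.

First, $\Gamma$ fixes no point of $X_2$. Otherwise we obtain a homomorphism $\Gamma\to K^\times/E^\times$, whose image has finite exponent because $\det\Ad=1$. Its kernel has finite index and has traces in $E$, which is impossible.

Second, the common stabilizer $\Lambda$ of two distinct $E$-forms $\cB$, $\cB'$ is not fibrewise dense. Otherwise $[\Lambda,\Lambda]$ would be fibrewise dense with $\Ad[\Lambda,\Lambda]\subset\cB\cap\cB'$, and Lemma \ref{forms} would give $\cB=\cB'$. Hence the set $X_2'$ of pairs of distinct points in a common orbit maps equivariantly to $X_1$, and has no invariant mean.

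Suppose now that $\xi_j\in\ell^2(X_2)$ are almost invariant unit vectors. We may take each of them to be supported on one orbit. The vectors $\xi_j\otimes\xi_j$ are almost invariant, so their restrictions to $X_2'$ tend to zero. Thus $\sum_x|\xi_j(x)|^4\to1$, and $\xi_j$ concentrates at a single point. For large $j$ this point is fixed by $\Omega$, a contradiction.
\end{proof}

Let $D$ be as in Lemma \ref{finite}(3), and let $O[G]_{\le D}$ be the module of polynomial functions of degree at most $D$ in the matrix entries.

\begin{lemma}\label{large}
There are $k_0$ and $c>0$ such that the following holds for large $\ell$. Let $A\subset B_{2\ell}$ be symmetric with $m_\ell(A)\ge e^{-3\kappa\ell}$.
\begin{enumerate}
\item The projection of $A$ to each $G_i$ has at least $e^{\kappa\ell}$ elements.
\item There are boundedly many elements $e_t\in A^{k_0}$ such that the $\Ad(e_t)$ span a submodule of index $e^{O(\ell)}$ in $\cM$, and the evaluations at the $e_t$ span a submodule of index $e^{O(\ell)}$ in the dual of $O[G]_{\le D}$.
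\item The set $T$ of traces of $A^{k_0}$ lies in no proper semisimple subring, and its projection to each $K_i$ has at least $e^{c\ell}$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{approx}(1), the group $\langle A\rangle$ is full. Applied to the kernels of the projections, the same result gives (1). The $K$-span of $\Ad(A^k)$ increases with $k$ until it is stable under $\langle A\rangle$, at which point it is everything. The same holds for the evaluations. This takes boundedly many steps, and the indices in (2) are bounded by determinants with $h=O(\ell)$. After increasing $k_0$, the first assertion of (3) follows from Lemma \ref{forms}. The second follows from (1), since $\Ad(a)$ is determined by the traces of the elements $ae_t$.
\end{proof}

\subsection{A consequence of Kneser's theorem}

\begin{lemma}\label{combine}
Given $x_1,\dots,x_r\in O$, there is a polynomial $z$ in them over $\F_p$, without constant term and of degree $O_r(1)$, with the following properties. We have $\max(1,|z|_v)\ge|x_j|_v$ for all $j$ and all $v\in S$. If the $i$-th component of some $x_j$ is not in $K_i^p$, then neither is that of $z$.
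\end{lemma}

\begin{proof}
It suffices to treat two elements $x,y$. Take $z=x^a+y$ with $a$ prime to $p$. The first property can fail only if $|x^a|_v=|y|_v>1$ for some $v\in S$. The second can fail only if $ax^{a-1}dx=-dy\ne0$ in some component. Each place and each component excludes at most one value of $a$.
\end{proof}

We use Kneser's theorem for field extensions (\cite{HLX}, and \cite{BSZ} without separability). If $U$ and $W$ are non-zero subspaces of a finite field extension of $F$, then
\[
\dim UW\ge\dim U+\dim W-\dim\Stab(UW).
\]
Here $UW$ is the span of the products, and $\Stab(X)$ is the field $\{x:xX\subset X\}$. The next proposition is a crude form of Castelnuovo's bound for the arithmetic genus of a curve.

\begin{proposition}\label{castelnuovo}
Fix $c>0$ and let $\ell$ be large. Let $V\subset O$ be an $\F_p$-subspace that contains $1$ and lies in no proper semisimple subring. Suppose that $h\le\ell/c$ on $V$, and that each projection $V_i\subset K_i$ has dimension at least $c\ell$. Then there is a set $\cE$ of primes with $w(\cE)=O_c(\ell)$ such that the ring $R=\F_p[V]$ maps onto $O/\fa$ for every $\fa$ prime to $\cE$.
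\end{proposition}

\begin{proof}
Apply Lemma \ref{combine} to elements of $V$ that maximize the absolute values at the places of $S$. We obtain $u\in R$, with $h(u)=O(\ell)$, whose polar divisor $D_u$ bounds the poles of all elements of $V$. It is non-constant in each component. So $F=\F_p(u)$ is a subfield of $K$, and $e=\dim_FK=O(\ell)$. Let $O'=\prod O_i'\subset O$ be the integral closure of $\F_p[u]$ in $K$. It contains $R$. Put $W=FV$; this space generates $K$ as an $F$-algebra.

If $x\in V_i\cap uO_i'$, then $x/u$ has no poles and is a constant. Moreover, elements of $O_i'$ that are $\F_p$-independent modulo $u$ are $F$-independent. Hence the projection $W_i$ has $F$-dimension at least $c\ell-O(1)$.

Suppose that $W_i^j\ne K_i$, and put $F'=\Stab(W_i^j)$ and $W'=F'W_i$. The first $j$ powers of $W'$ all have stabilizer $F'$. As $W_i$ generates $K_i\ne F'$ and contains $1$, we have $\dim W'\ge2\dim F'$. Kneser's theorem gives
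\[
e\ge\dim W_i^j\ge j\dim W'-(j-1)\dim F'\ge\tfrac j2\dim W_i .
\]
Therefore $W^j$ projects onto each $K_i$ for some $j=O_c(1)$.

For $i\ne i'$ there is an element of $W^{2j}$ that vanishes in $K_{i'}$ but not in $K_i$. Otherwise $W^j$ and $W^{2j}$ would have the same image in $K_i\times K_{i'}$, and this image would be a proper subalgebra containing the image of $W$. Multiplying these elements over $i'\neq i$, and then by $W^j$, we obtain $W^{j'}=K$ for $j'=2sj$.

Choose an $F$-basis $b_1,\dots,b_e$ of $K$ consisting of products of $j'$ elements of $V$. The ring $O'$ is the union of the Riemann--Roch spaces $L(mD_u)$, whose $\F_p$-dimensions are at most $me+O(1)$. The intersection $R\cap L(mD_u)$ contains the independent elements $u^ab_t$ with $0\le a\le m-j'$. Hence
\[
\dim_{\F_p}O'/R\le j'e+O(1)=O_c(\ell).
\]

Let $\cE$ be the set of primes of $O$ lying over the support of the $R$-module $O'/R$. For a maximal ideal $\mathfrak n$ in this support put $\delta_{\mathfrak n}=\log|(O'/R)_{\mathfrak n}|$. The cokernel of $R/\mathfrak n\to\prod_{\p|\mathfrak n}O/\p$ is a quotient of $(O'/R)_{\mathfrak n}$. Thus $\sum_{\p|\mathfrak n}w(\p)\le\delta_{\mathfrak n}+\log|R/\mathfrak n|\le2\delta_{\mathfrak n}$, and $w(\cE)=O_c(\ell)$. If $\fa$ is prime to $\cE$, then the cokernel of $R\to O/\fa$ is a common quotient of two modules with disjoint supports, so it vanishes.
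\end{proof}

\subsection{Proof of Theorem \ref{approx}(2)}
By \eqref{short} we may apply Lemma \ref{large} to $A=\Delta\cap B_{2\ell}$. Apply Proposition \ref{castelnuovo} to the $\F_p$-span of $T\cup\{1\}$. Add to the resulting set $\cE$ the primes that are not good, the primes of norm below a large constant, and the primes supporting the cokernels in Lemma \ref{large}(2). We still have $w(\cE)=O(\ell)$.

Let $\p\notin\cE$. The image of $\Delta$ in $H_\p$ lies in no hypersurface of degree at most $D$, and its traces generate $O/\p$. By Lemma \ref{finite}(3), the image is $H_\p$.

Next we show that $\Delta$ maps onto $G(O/\p^2)$. If not, its image meets the kernel $\g/\p\g$ trivially, by Lemma \ref{finite}(6), and so is isomorphic to $H_\p$. Let $F\subset O/\p^2$ be the coefficient field. The trace modulo $F$ then defines a function
\[
f:H_\p\longrightarrow(O/\p^2)/F\simeq F .
\]
It is non-zero, since the traces generate $O/\p^2$. It is an $F$-linear function of $\Ad(x)\in\cM/\p^2\cM$, so its translates span a space of bounded dimension. Choose a basis of this space consisting of translates of $f$. Their supports cover $H_\p$, so the support of $f$ has density $\gg1$.

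On the other hand, if $x$ has order prime to $p$, then $x^{p^a}=x$ for some $a\ge1$. Its trace is then equal to its own $p^a$-th power and lies in $F$. By Lemma \ref{finite}(1), the support of $f$ has density $O(|\p|^{-1})$. This is a contradiction.

Since $\g/\p\g$ is perfect, taking commutators shows that a subgroup mapping onto $G(O/\p^2)$ is dense in $G(O_\p)$. This applies to $\Delta$. By Lemma \ref{finite}(1) and (6) it also applies to the commutator subgroup of $G(O_\p)$. So $G(O_\p)$ is topologically perfect, and its only finite simple quotient is $H_\p$ modulo its centre.

Let $\p,\p'\notin\cE$ be distinct. If $\Delta$ were not dense in $G(O_\p)\times G(O_{\p'})$, then by Goursat's lemma it would lie in the graph of an isomorphism between the simple quotients. By Lemma \ref{finite}(4), its traces would lie in the graph of a field isomorphism $O/\p\to O/\p'$. This is impossible, since they generate $O/\p\p'$. Finally, a subgroup of a finite product of perfect groups that maps onto every pair of factors is the whole product. The theorem follows. \qed

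\section{Square-free moduli}\label{secsf}

\subsection{Statement of the result}

\begin{theorem}\label{squarefree}
There is a constant $C_1$ such that for every $M\ge1$ there exists $k$ for which the following holds whenever $\ell$ is large in terms of $M$. Let $A\subset\Gamma$ be symmetric with $m_\ell(A)\ge e^{-\kappa\ell}$, and let $P$ be a set of primes with $w(P)\le M\ell$. Then there is a set $I\subset P$ of good primes with $w(P\setminus I)\le C_1\ell$ such that:
\begin{enumerate}
\item $A^k$ maps onto $H_I$;
\item there is $X\subset A^k\cap\Gamma(\fr_I)$ with $|X|\le k$ such that $X\not\subset\Gamma(\p^2)$ for each $\p\in I$.
\end{enumerate}
\end{theorem}

In this section $A$ and $P$ are as in the theorem, and implied constants are independent of $M$ unless indicated. Only finitely many primes have bounded norm. Hence $|P|=o(\ell)$ for fixed $M$, and we may assume that all primes in $P$ are good and large in terms of $M$.

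\subsection{Products of conjugates}
Order $P$, and let $\theta_\p\ge1$ be given. A non-empty subset of $H_I$ is a \emph{$\theta$-tree} if every proper initial segment of one of its elements has at least $\theta_\p$ continuations in the next coordinate $\p$.

\begin{lemma}\label{tree}
For every non-empty $Y\subset H_J$ there is $I\subset J$ such that the projection of $Y$ to $H_I$ contains a $\theta$-tree and
\[
|Y|\le2^{|J|}\,|H_I|\prod_{\p\in J\setminus I}\theta_\p .
\]
\end{lemma}

\begin{proof}
Let $\mathcal I(Y)$ be the family of sets $I$ for which the projection contains a $\theta$-tree. We show by induction on $|J|$ that
$|Y|\le\sum_{I\in\mathcal I(Y)}|H_I|\prod_{\p\in J\setminus I}\theta_\p$.
Let $\p$ be the first prime of $J$, and sum the inductive bounds for the non-empty fibres $Y_x$, $x\in H_\p$. Suppose that $I'$ belongs to $\mathcal I(Y_x)$ for exactly $a>0$ values of $x$. If $a\ge\theta_\p$, then $I'\cup\{\p\}\in\mathcal I(Y)$, and we use $a\le|H_\p|$. Otherwise $I'\in\mathcal I(Y)$, and we use $a\le\theta_\p$.
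\end{proof}

The next lemma is related to results on products of conjugates of a subset of a simple group (cf.\ \cite{GPSS}). Here the conjugating elements are equidistributed in each factor, but not jointly.

\begin{lemma}\label{conjugates}
There are $P_0\subset P$ with $w(P\setminus P_0)\le C\ell$ and $k_1=O_M(1)$ with the following property. Suppose that $J\subset P_0$ and that $Y\subset\Gamma$ has at least $e^{\kappa\ell}$ distinct images in $H_J$. Then there is $I'\subset J$ with $w(I')\gg\ell$ such that $H_{I'}$ is covered by the products of at most $k_1$ elements $xyx^{-1}$ with $x\in A^{k_1}$ and $y\in Y$.
\end{lemma}

\begin{proof}
Put $\tau=\kappa/M$. Let $\alpha$ be the restriction to $A$ of a left translate of $\mu^{*\ell}$ with $\alpha(A)\ge e^{-\kappa\ell}$. Choose a maximal set $P_1\subset P$ for which there are left cosets of proper subgroups of the $H_\p$, $\p\in P_1$, whose common preimage $A'\subset A$ satisfies
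\[
\alpha(A')\ge e^{-\kappa\ell-\tau w(P_1)}.
\]
The right-hand side is at least $e^{-2\kappa\ell}$, so $w(P_1)\le C\ell$ by Theorem \ref{approx}. Put $P_0=P\setminus P_1$. By maximality, the measure $\alpha$ conditioned on $A'$ gives mass at most $|\p|^{-\tau}$ to each left coset of a proper subgroup of $H_\p$, for $\p\in P_0$. Lemma \ref{finite}(5) yields a probability measure $\nu$ on $A^{O_M(1)}$ whose image in each $H_\p$, $\p\in P_0$, is at most twice the uniform measure.

Apply Lemma \ref{tree} to the image of $Y$ with $\theta_\p=|\p|^{\tau/2}$. As $\prod\theta_\p\le e^{\kappa\ell/2}$, we get a $\theta$-tree in the image of $Y$ in $H_{I_1}$, with $w(I_1)\gg\ell$. Let $m=\lceil4N^2/\tau\rceil$. Choose $y_1,\dots,y_m$ independently from the tree, each coordinate being uniform among the possible continuations. Choose $x_1,\dots,x_m$ independently according to $\nu$, and put
\[
z=\prod_{t=1}^mx_ty_tx_t^{-1}\in H_{I_1}.
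\]

Fix $\p\in I_1$ and condition on the earlier coordinates of all the $y_t$. Then the $\p$-coordinate of $y_t$ has a law $\alpha_t$ that is uniform on at least $\theta_\p$ elements. For a non-trivial irreducible representation $\rho$ of $H_\p$ with character $\chi$, Lemma \ref{finite}(2) gives
\[
\frac{\|\rho(\alpha_t)\|_{HS}^2}{\dim\rho}=\sum_{a,b}\alpha_t(a)\alpha_t(b)\frac{\chi(a^{-1}b)}{\chi(1)}\le O(\theta_\p^{-1})+|\p|^{-1/3}\le|\p|^{-\tau/4}.
\]
Let $\zeta_x$ be the conditional law of $z_\p$ for given $x=(x_t)$. If the $x_t$ were uniform in $H_\p$, then Schur's lemma would give
\[
\mathbb E_x\|\zeta_x\|_2^2=\frac1{|H_\p|}\sum_\rho(\dim\rho)^2\prod_{t=1}^m\frac{\|\rho(\alpha_t)\|_{HS}^2}{\dim\rho}\le\frac2{|H_\p|}.
\]
For our $x_t$ we therefore have $\mathbb E_x\|\zeta_x\|_2^2\le2^{m+1}/|H_\p|$. The entropy of $\zeta_x$ is at least $-\log\|\zeta_x\|_2^2$. By Jensen's inequality, its mean is at least $\log(|H_\p|/2^{m+1})$.

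The earlier coordinates of $z$ are functions of $x$ and of the earlier coordinates of the $y_t$. By the chain rule, the entropy of $z$ given $x$ is thus at least $\log|H_{I_1}|-O_M(|P|)$. So for some $x$ the values of $z$ form a set of density $e^{-o(\ell)}$ in $H_{I_1}$.

Apply Lemma \ref{tree} to this set with $\theta_\p=|H_\p||\p|^{-1/10}$. We get a $\theta$-tree in $H_{I'}$ with $w(I_1\setminus I')=o(\ell)$. By Lemma \ref{finite}(2), applied to one coordinate after another, every element of $H_{I'}$ is a product of three elements of this tree.
\end{proof}

\subsection{Elements of the congruence kernel}
We use the following theorem \cite{BCLR}. If a map $\psi$ between finite groups satisfies $\psi(x)\psi(y)\ne\psi(xy)$ for a proportion $\epsilon<1/6$ of all pairs, then it differs from a homomorphism on a proportion at most $2\epsilon$ of the points.

\begin{lemma}\label{kernel}
Suppose that $I\subset P$ and that $A^k$ maps onto $H_I$. Let $Q_\p=G(O/\p^2)$ for $\p\in I$, and let $Q_\p$ be $H_\p$ modulo its centre for $\p\notin I$. Let $J\subset P$ satisfy $w(J)\ge200N^2C\ell$. Then there is $g\in A^{3k}\cap\Gamma(\fr_I)$ that is non-trivial in $Q_\p$ for all $\p$ in a subset of $J$ of weight at least $w(J)/100$.
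\end{lemma}

\begin{proof}
Suppose not. Write $\pi:\Gamma\to H_I$ for the reduction map. Choose a section $\psi:H_I\to A^k$, and let $\psi_\p$ be its composition with $\Gamma\to Q_\p$. The elements $\psi(x)\psi(y)\psi(xy)^{-1}$ lie in $A^{3k}\cap\Gamma(\fr_I)$. Averaging over $x$ and $y$, we find $J_0\subset J$ with $w(J_0)\ge w(J)/2$ such that, for $\p\in J_0$, the map $\psi_\p$ is multiplicative on all but $1/50$ of the pairs. It then agrees with a homomorphism $\phi_\p:H_I\to Q_\p$ on all but $1/25$ of the points.

For $a\in A$ let $J(a)$ be the set of $\p\in J_0$ for which the image of $a$ in $Q_\p$ is $\phi_\p(\pi(a))$. Consider the element $a\psi(y)\psi(\pi(a)y)^{-1}\in A^{3k}\cap\Gamma(\fr_I)$ for uniform $y\in H_I$. If $\p\in J_0\setminus J(a)$, it is non-trivial in $Q_\p$ with probability more than $1/2$. Hence $w(J_0\setminus J(a))\le w(J)/50$, and $w(J(a))\ge w(J)/3$.

There are at most $2^{|P|}=e^{o(\ell)}$ possibilities for $J(a)$. So for some $J_1\subset J_0$ with $w(J_1)\ge w(J)/3$, the subgroup
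\[
\Delta=\{\gamma\in\Gamma:\text{the image of $\gamma$ in $Q_\p$ is $\phi_\p(\pi(\gamma))$ for all $\p\in J_1$}\}
\]
satisfies $m_\ell(\Delta)\ge e^{-2\kappa\ell}$. The image of $\Gamma$ in $H_I\times\prod_{\p\in J_1}Q_\p$ has order at least $e^{w(J_1)}|H_I|$, while that of $\Delta$ has order at most $|H_I|$. By Theorem \ref{approx}, the index of the second image in the first is at most $e^{2N^2C\ell}$. Thus $w(J)\le6N^2C\ell$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{squarefree}}
We enlarge a set $I\subset P_0$, starting from the empty set, so that a bounded power $A^k$ always maps onto $H_I$. Suppose that $w(P_0\setminus I)\ge200N^2C\ell$. Lemma \ref{kernel} gives $g\in A^{3k}\cap\Gamma(\fr_I)$ that is non-central at all primes of a set $J\subset P_0\setminus I$ with $w(J)>C\ell$. Let $\Delta$ be the preimage of the centralizer of $g$ in $H_J$. By Theorem \ref{approx} we have $m_\ell(\Delta)<e^{-3\kappa\ell}$. Hence $A$ meets at least $e^{2\kappa\ell}$ left cosets of $\Delta$, and Lemma \ref{conjugates} applies to $Y=\{aga^{-1}:a\in A\}$.

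We obtain $I'\subset J$ with $w(I')\gg\ell$ and $k'$ such that $A^{k'}\cap\Gamma(\fr_I)$ maps onto $H_{I'}$. Then $A^{k+k'}$ maps onto $H_{I\cup I'}$. After $O(M)$ steps we have (1), with $w(P\setminus I)=O(\ell)$.

For (2), start with $X=\emptyset$. Apply Lemma \ref{kernel} to $J=\{\p\in I:X\subset\Gamma(\p^2)\}$, add the resulting element to $X$, and repeat. After $O_M(1)$ steps we have $w(J)<200N^2C\ell$, and we remove $J$ from $I$. \qed

\section{Sums in the adjoint representation}\label{secring}

\subsection{Statement of the result}
For a symmetric set $A\subset\Gamma$ let $R_k\subset\cM$ be the set of sums of at most $k$ elements of $\Ad(A^k)$. A polynomial over $\F_p$ of bounded degree in boundedly many elements of $R_k$ lies in $R_{k'}$ for a bounded $k'$.

\begin{theorem}\label{ring}
For every $\eta>0$ there exist $\delta>0$ and $k$ such that the following holds for all large $n$. If $A$ is symmetric, $m_n(A)\ge e^{-\delta n}$ and $w(\m)\le n$, then $R_k$ has density at least $e^{-\eta n}$ in $\cM/\m\cM$.
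\end{theorem}

The proof uses a large integer $r$ and a small number $\alpha>0$, chosen at the end in this order. Implied constants are independent of them unless indicated. Put $\ell=\lfloor\alpha n\rfloor$ and $\delta=\kappa\alpha/2$, so that $m_\ell(A)\ge e^{-\kappa\ell}$. By \eqref{short} we may replace $A$ by $A^2\cap B_{2\ell}$.

Fix $d$. Let $O^{(d)}$ and $\cM^{(d)}$ be the products of the components of $O$ and $\cM$ with $\dim\g_i=d$. Call an element of $\cM$ \emph{$d$-supported} if it vanishes in the components with $\dim\g_i<d$. It suffices to show that the $d$-supported elements of $R_k$ have density at least $e^{-\eta n/s}$ in $\cM^{(d)}/\m\cM^{(d)}$. Indeed, choose representatives for each $d$ and add them. The summands can be recovered from the sum modulo $\m$, in increasing order of $d$.

\subsection{Construction of a scalar}

\begin{lemma}\label{scalar}
There is a $d$-supported element $z\in R_{O(1)}$ whose projection to $\cM^{(d)}$ is a scalar $u_0\in O^{(d)}$ with the following property. Each component $u_{0,i}$ lies outside $K_i^p$ and satisfies $\ell\ll h(u_{0,i})\ll\ell$.
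\end{lemma}

\begin{proof}
By \cite{Ra} there is a multilinear non-commutative polynomial $f$ over $\F_p$ whose values on $d\times d$ matrices are scalars and are not all zero. It vanishes on smaller matrices, as one sees by embedding them in a corner. Its values on $\Ad(A^k)$, for bounded $k$, are thus $d$-supported elements of $R_{O(1)}$ that are scalars in $\cM^{(d)}$, with $h=O(\ell)$. By Lemma \ref{combine} it suffices to find, for each $i$ with $\dim\g_i=d$, one value whose $i$-th component has $h\gg\ell$ and one whose $i$-th component is not in $K_i^p$.

By Lemma \ref{large}(2) we can fix all arguments of $f$ but the first in $\Ad(A^{k_0})$ so as to obtain a non-zero linear form $\phi$ on $\End(\g_i)$. Since this algebra is simple, an element $x$ of it is determined by the values $\phi(\Ad(e_t)x\Ad(e_{t'}))$. By Lemma \ref{large}(1), $\phi$ takes at least $e^{c\ell}$ values on $\Ad(A^{2k_0+1})$, for some $c>0$. By \eqref{RR}, one of them has $h\gg\ell$.

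The $K_i^p$-span of $\Ad(A^k)$ in $\End(\g_i)$ is an algebra $\cB$ for some $k=O(1)$. It spans $\End(\g_i)$ over $K_i$, so it is simple with centre $K_i^p$ or $K_i$. In the first case its traces lie in $K_i^p$, contrary to Lemma \ref{large}(3). Hence $\cB=\End(\g_i)$, and $\phi$ takes a value outside $K_i^p$ on $\Ad(A^k)$.
\end{proof}

\subsection{Proof of Theorem \ref{ring}}
We work in $\cM^{(d)}$. Let $\varphi\in\F_p[x]$ be irreducible of degree $r$, where $r$ exceeds the degrees over $\F_p$ of the places in $S$, and put $u=\varphi(u_0)$. Then $u$ lies in the projection of $R_{O_r(1)}$ and has no zeros in $S$. Therefore
\[
w(u_iO_i)=h(u_i)=r\,h(u_{0,i})\asymp r\ell .
\]
The extension $K_i/\F_p(u_{0,i})$ is separable of degree $O(\ell)$. The multiplicities of the zeros of $u_i$ are ramification indices of this extension. By the Riemann--Hurwitz formula, the set $P$ of primes of $O^{(d)}$ dividing $u$ satisfies
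\[
w(P)\ge w(uO^{(d)})-O(\ell).
\]

Apply Theorem \ref{squarefree} to $P$, with $M=O(r)$, and then Lemma \ref{finite}(6) to each prime of $I$. We find that $R_{O_r(1)}$ has density at least $e^{-O(|I|)}\ge e^{-\ell}$ in $\cM^{(d)}/\fr_I\cM^{(d)}$. Since $w(P\setminus I)\le C_1\ell$, its projection contains a set $\mathcal D$ of elements that are distinct modulo $u$, with
\[
|\mathcal D|\ge e^{-O(\ell)}\,|\cM^{(d)}/u\cM^{(d)}| .
\]
The implied constant here does not depend on $r$.

Let $J=\lceil n/\min_ih(u_i)\rceil$ and put
\[
\Sigma=\Big\{\sum_{j=0}^{J-1}u^jx_j:x_j\in\mathcal D\Big\}.
\]
These sums are distinct, so $|\Sigma|=|\mathcal D|^J$. They lie in the projection of $R_k$ for some $k=O_{r,\alpha}(1)$. They also lie in the additive group
\[
\mathcal L=\{x\in\cM^{(d)}:\|x\|_v\le e^{O_r(\ell)}|u|_v^J\text{ for the places $v\in S$ of these components}\},
\]
where the norms are taken in a fixed basis. We have $Jh(u_i)\ge n\ge w(\m)$ for each $i$. So \eqref{RR}, applied to the coordinates, gives
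\[
|\mathcal L\cap\m\cM^{(d)}|\le e^{O_r(\ell)}\,\frac{|\cM^{(d)}/u\cM^{(d)}|^J}{|\cM^{(d)}/\m\cM^{(d)}|}.
\]
This bounds the fibres of the reduction of $\Sigma$ modulo $\m$. Hence $\Sigma$ has density at least $e^{-O(J\ell)-O_r(\ell)}$ in $\cM^{(d)}/\m\cM^{(d)}$.

Multiplication by $z$ makes our elements $d$-supported. Its kernel on $\cM^{(d)}/\m\cM^{(d)}$ has order $e^{O(\ell)}$. As $J\ell=O(n/r)+\ell$, the resulting density is at least
\[
e^{-O(n/r)-O_r(\alpha n)} .
\]
Choosing $r$ large and then $\alpha$ small finishes the proof. \qed

\section{Arbitrary moduli}\label{secall}

\subsection{The congruence layers}
Let $\m$ be an ideal, and choose a generator $\varpi$ of $\m$ in $\prod_{\p|\m}O_\p$. Since $G$ is smooth, the map $x\mapsto\varpi^{-j}(x-1)$ identifies $G(\m^j)/G(\m^{j+1})$ with $\g/\m\g$ for each $j\ge1$. We call the image of $x$ its \emph{leading term}. On leading terms, conjugation induces $\Ad$, and the commutator $G(\m)\times G(\m^j)\to G(\m^{j+1})$ induces the Lie bracket.

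\begin{proposition}\label{layers}
For all $\eta>0$ and $b\ge1$ there exist $\delta>0$ and $k$ such that the following holds for all large $n$. Let $A$ be symmetric with $m_n(A)\ge e^{-\delta n}$, and let $w(\m)\le n$. Let $X\subset A^b\cap\Gamma(\m)$ satisfy $|X|\le b$ and $X\not\subset\Gamma(\p\m)$ for each $\p|\m$. Let $\mathcal N$ be the normal closure of $X$ in $\Gamma$. Then $A^k\cap\mathcal N$ has density at least $e^{-\eta n}$ in $G(\m)/G(\m^b)$.
\end{proposition}

\begin{proof}
Put $\ell=\lfloor\alpha n\rfloor$ with $\alpha$ small. For $\delta\le\kappa\alpha/2$ we may take the elements $e_t$ given by Lemma \ref{large} for $A^2\cap B_{2\ell}$. There is an ideal $\fb$ with $w(\fb)=O(\ell)$ such that the span of the $\Ad(e_t)$ contains $\fb\cM$. Since $\ad:\g\to\cM$ is injective, we may also arrange that $\cM[Y,\g]\supset\fb\g$ locally at $\p$, for all $\p$ and all $Y\in\g\setminus\p\g$.

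Define $X_j\subset\mathcal N\cap\Gamma(\m^j)$ by
\[
X_1=X,\qquad X_{j+1}=\{[x,e_tye_t^{-1}]:x\in X,\ y\in X_j,\ \text{all }t\}.
\]
Let $U_j\subset\g/\m\g$ be the $\cM$-submodule generated by the leading terms of $X_j$. At each $\p|\m$, some leading term of $X$ is non-zero modulo $\p$. Hence $U_1=\g/\m\g$. Moreover, $U_{j+1}$ contains $\cM[Y,\fb U_j]$ for each leading term $Y$ of $X$. By induction $U_j\supset\fb^{2j-2}(\g/\m\g)$, so $U_j$ has index $e^{O(j\ell)}$.

By Theorem \ref{ring}, for any $\eta'>0$ and suitable $\delta$ and $k'$, the set $R_{k'}$ has density at least $e^{-\eta'n}$ in $\cM/\m\cM$. Consider the sums $\sum r_YY$ with $r_Y\in R_{k'}$, taken over the leading terms $Y$ of $X_j$. They have density at least $e^{-\eta'|X_j|n}$ in $U_j$. Each of them is the leading term of a product of boundedly many conjugates of elements of $X_j$ by elements of $A^{k'}$.

Multiply representatives of these leading terms for $j=1,\dots,b-1$. The products are distinct modulo $\m^b$, and their density is at least $e^{-O_b((\eta'+\alpha)n)}$. It remains to take $\eta'$ and $\alpha$ small.
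\end{proof}

\subsection{Proof of Theorem \ref{product}}
We may assume that $\varepsilon$ is small, and it suffices to prove the theorem with $O(\varepsilon)$ in place of $\varepsilon$. Below, $k$ denotes various integers that are bounded in terms of $\varepsilon$. We take $\delta$ small enough for each of the finitely many applications of the previous results.

Write $\q=\prod\p^{n_\p}$. By the pigeonhole principle there are integers $L\ge1$ and $L'\ge L/\varepsilon$, bounded in terms of $\varepsilon$, such that the primes with $L\le n_\p<L'$ contribute at most $\varepsilon n$ to $w(\q)$. Let $\q_1$ be the part of $\q$ with $n_\p<L$, and $\q_2$ the part with $n_\p\ge L'$. The division into small and large exponents is as in \cite{BV}; for the use of commutators to join the two parts, compare \cite{TZ}.

\medskip\noindent\emph{Large exponents.} Put $\m_0=\prod_{\p|\q_2}\p^{\lceil n_\p/L'\rceil}$, so that $w(\m_0)\le2n/L'$. Let $\ell_1=\lceil(2N^2+1)n/(\kappa L')\rceil$. Then $\ell_1\le n$, so $m_{\ell_1}(A)\ge e^{-\delta n}$. Hence a left translate of $A$ contains a set $Y\subset B_{\ell_1}$ that lies in one coset of $\Gamma(\m_0)$ and satisfies
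\[
\mu^{*\ell_1}(Y)\ge e^{-\delta n-2N^2n/L'}>s\,e^{-4\kappa\ell_1}.
\]
Apply Theorem \ref{approx}(1) to the kernels of the $s$ projections. We find $y,y'\in Y$ such that
\[
g=y^{-1}y'\in A^2\cap\Gamma(\m_0)\cap B_{2\ell_1}
\]
is non-trivial in every $G_i$.

Let $\m$ be the part, at the primes dividing $\q_2$, of the ideal generated by the entries of $g-1$. Then $w(\m)=O(n/L')$ and $\m_0|\m$, so $\q_2|\m^{L'}$. Apply Proposition \ref{layers} to $X=\{g\}$ with $\eta=\varepsilon$. Since $|G(O/\m)|=e^{O(\varepsilon n)}$, we obtain:
\begin{equation}\label{largeexp}
\text{$A^k$ has density at least $e^{-O(\varepsilon n)}$ in $G(O/\q_2)$.}
\end{equation}

\noindent\emph{Small exponents.} The primes at which $\Ad(g)\equiv1$ have total weight $O(n/L')=O(\varepsilon n/L)$. Apply Theorem \ref{squarefree} to the remaining primes dividing $\q_1$, with $\ell=\lfloor\varepsilon n/L\rfloor$ and $M=2L/\varepsilon$. Let $I$ and $X$ be the resulting sets, and let $\q_I$ be the part of $\q$ at $I$. The omitted primes have weight $O(\varepsilon n/L)$ and exponents less than $L$. Therefore
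\begin{equation}\label{rest}
w(\q)-w(\q_I\q_2)=O(\varepsilon n).
\end{equation}

In a non-abelian simple group, no non-trivial element commutes with all its conjugates. Since $A^k$ maps onto $H_I$, we can therefore define
\[
g_0=g,\qquad g_{j+1}=[g_j,a_jg_ja_j^{-1}],\qquad a_j\in A^k,
\]
in such a way that each $g_j$ is non-central in $H_\p$ for every $\p\in I$. We have $g_j\in\Gamma(\m^{2^j})$, so $g_j\in\Gamma(\q_2)$ once $2^j\ge L'$. By Lemma \ref{finite}(2), products of boundedly many conjugates of this element cover $H_I$. Thus
\begin{equation}\label{onto}
\text{$A^k\cap\Gamma(\q_2)$ maps onto $H_I$.}
\end{equation}

For $\p\in I$, the group $H_\p$ fixes no non-zero vector of $\g/\p\g$. So by \eqref{onto}, for each $x\in X$ there is $y_x\in A^k\cap\Gamma(\q_2)$ that moves the leading term of $x$ at every $\p\in I$ where this term is non-zero. The set
\[
X'=\{[y_x,x]:x\in X\}\subset\Gamma(\q_2)\cap\Gamma(\fr_I)
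\]
then satisfies the hypotheses of Proposition \ref{layers} for the ideal $\fr_I$. Its normal closure lies in $\Gamma(\q_2)$. Hence $A^k\cap\Gamma(\q_2)$ has density at least $e^{-\varepsilon n}$ in $G(\fr_I)/G(\fr_I^L)$. By \eqref{onto}, after increasing $k$, it has at least this density in $G(O/\fr_I^L)$, and so also in $G(O/\q_I)$.

Together with \eqref{largeexp}, this shows that $A^k$ has density at least $e^{-O(\varepsilon n)}$ in $G(O/\q_I\q_2)$. By \eqref{rest}, the same holds in $G(O/\q)$. This proves Theorem \ref{product}, and with it Theorem \ref{main}. \qed

\appendix
\section{Finite groups of Lie type}

We collect here the properties of the groups $H_\p$ that were used above. For almost all $\p$, the reduction of $G$ is simply connected and absolutely almost simple, of the same type as the corresponding generic fibre. Its Lie algebra is then perfect and absolutely irreducible. The admissibility of $p$ excludes special isogenies, and hence Suzuki and Ree subgroups.

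\begin{lemma}\label{finite}
For all primes $\p,\p'$ outside a finite set the following holds, where $H=H_\p$, $F=O/\p$ and $q=|\p|$.
\begin{enumerate}
\item $H$ is perfect, its centre $Z$ has bounded order, and $H/Z$ is simple. The elements of order divisible by $p$ have density $O(1/q)$.
\item Every non-trivial irreducible character satisfies $\chi(1)\ge q^{1/2}$, and $|\chi(x)|\le q^{-1/3}\chi(1)$ for $x\notin Z$. Proper subgroups have index at least $q^{1/2}$. The product of three sets of density at least $q^{-1/10}$ is $H$. The $(3N^2+1)$-th power of a non-central conjugacy class is $H$.
\item There is $D$, independent of $\p$, with the following property. If $\Lambda$ is a proper subgroup of $H$, then either a non-zero function of degree at most $D$ on $G_{\bar F}$ vanishes on $\Lambda$, or the traces of $\Lambda$ lie in a proper subfield of $F$.
\item An isomorphism between the simple quotients of $H_\p$ and $H_{\p'}$ transforms traces by a field isomorphism $O/\p\to O/\p'$.
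\item For each $\tau>0$ there is $m$ with the following property. Suppose that $q\ge m$ and that a probability measure $\nu$ on $H$ gives mass at most $q^{-\tau}$ to each left coset of each proper subgroup. Then $(\check\nu*\nu)^{*m}\le2/|H|$ pointwise, where $\check\nu(x)=\nu(x^{-1})$.
\item The sums of $N^4$ elements of $\Ad(H)$ have density $\gg1$ in $\End(\g/\p\g)$. The $\F_p[H]$-module $\g/\p\g$ is irreducible and non-trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) See \cite{St}. The elements that are not regular semisimple lie in a proper subvariety of bounded degree.

(2) The two character bounds are weak forms of the theorems of Landazuri--Seitz \cite{LaS} and Gluck \cite{Gl}. The statements on subgroups and on three sets follow from the first bound, the latter by Gowers' argument \cite{Go}. The last statement follows from the second bound, Frobenius' class multiplication formula, and $|H|\le q^{N^2}$.

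(3) Suppose that the first alternative fails, with $D$ large. By the theorem of Larsen and Pink \cite[Theorem 0.5]{LP}, the image of $\Lambda$ in the adjoint group lies between the group of fixed points of a Frobenius map and its commutator subgroup. Let $q'$ be the order of the associated finite field. Then the traces lie in $\F_{q'}$, and $|\Lambda|\gg q'^{\dim G_{F}}$. Since $[H:\Lambda]\ge q^{1/2}$, we have $q'<q$.

(4) For large fields, such an isomorphism is induced by a field isomorphism and an isomorphism of the adjoint algebraic groups \cite[Theorems 30, 36, 37]{St}.

(5) This is the flattening argument of \cite{BG}. Let $\nu_j$ be the $2^j$-th convolution power of $\check\nu*\nu$; it satisfies the same bound on cosets as $\nu$. Put $\Theta=q^\epsilon$, with $\epsilon$ small in terms of $\tau$. For some $j=O(1/\epsilon)$ we have $\|\nu_{j+1}\|_2\ge\Theta^{-1}\|\nu_j\|_2$. The set $Y$ in \eqref{BSG} then generates $H$ and has at least $q^{\tau/2}$ elements. By the product theorem \cite{BGT,PS}, a generating set of $H$ with $|Y^3|\le\Theta^{O(1)}|Y|$ has at most $\Theta^{O(1)}$ or at least $|H|\Theta^{-O(1)}$ elements. Hence $\|\nu_j\|_2^2\le\Theta^{O(1)}/|H|$. By the degree bound in (2), $\nu_j^{*3}$ differs from the uniform measure by at most $\Theta^{O(1)}q^{-1/4}/|H|$ at each point.

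(6) Consider a generic fibre $G_i$ over an algebraic closure. The closures of the iterated sums of $\Ad(G_i)-1$ are irreducible and increasing. They stabilize after at most $N^4$ steps, at a connected subgroup of the additive group of $\End(\g_i)$. This subgroup is stable under left and right multiplication by $\Ad(G_i)$. Its Lie algebra is thus a non-zero two-sided ideal, so the subgroup is everything. Hence the sum map $G_i^{N^4}\to\End(\g_i)$ is dominant. This persists modulo almost all $\p$, and counting points in the fibres gives the first assertion. It follows that the $\F_p$-span of $\Ad(H)$ is a subring of bounded index in $\End(\g/\p\g)$. For large $q$ such a subring contains the scalars and is the whole algebra.
\end{proof}

\end{document}
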